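\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\Bi}{\mathrm{Bi}}
\newcommand{\step}[1]{\medskip\noindent{\bf \# Step #1}}

\title{Uniqueness and stability of travelling waves for the cane toads equation with bounded traits.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the travelling waves of the nonlocal cane toads equation with bounded traits. For all values of the parameters and every speed $c\ge c^*$, there is exactly one wave up to translation. It attracts every solution that starts at a finite weighted Hellinger distance from it, however large. Moreover, solutions with step-like initial data converge in shape to the wave of minimal speed. The main difficulty is the absence of a comparison principle. We replace it by a Lyapunov functional, whose weight is built from the spectral problem and from explicit estimates on the total density.
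\end{abstract}
\noindent{\bf AMS Class. No:} 35C07, 35K57, 35B35, 35Q92

\section{Introduction.}

We consider the model of \cite{BCMV} for a population structured by a position $x$ and a motility $\theta\in\Theta:=(\theta_{\min},\theta_{\max})$, with $0<\theta_{\min}<\theta_{\max}<+\infty$. Given a mutation rate $\alpha>0$ and a growth rate $r>0$, the density $n$ solves
\begin{equation}\label{main}
\begin{cases}
\partial_tn-\theta\partial_{xx}n-\alpha\partial_{\theta\theta}n=rn(1-\rho),\qquad \rho(t,x)=\displaystyle\int_\Theta n(t,x,\theta)\,d\theta,\\
\partial_\theta n(t,x,\theta_{\min})=\partial_\theta n(t,x,\theta_{\max})=0.
\end{cases}
\end{equation}
We take $x\in\R$; planar waves in higher dimension have the same profiles. The model was motivated by the cane toads of Australia, whose most mobile individuals gather at the edge of the invasion \cite{Ph}.

Bouin and Calvez \cite{BC} constructed a wave with a linearly determined speed $c^*$, and ruled out slower ones. They expected faster waves to exist as well. Turanova \cite{T} proved that solutions of the Cauchy problem are bounded, and pointed out that their convergence to a wave was unknown. Bouin, Henderson and Ryzhik \cite{BHR} located the front up to a bounded error, and stated the expected decay of the minimal wave. Girardin and Griette \cite{GG} showed that every wave tends to $|\Theta|^{-1}$ at the back. For finitely many traits, existence at all speeds $c\geq c^*$ and the behaviour at the edge are due to Girardin \cite{G1,G2}.

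Uniqueness or stability is known for related models in which all individuals disperse alike, see \cite{BJS} and \cite{GS}. The latter work uses a relative entropy and leaves unequal diffusivities open. We know of no uniqueness or stability result for the waves of \eqref{main}, in any range of parameters. We work with the definition of \cite{BC}.

\begin{definition}\label{def}
A travelling wave of speed $c\ge0$ is a solution $n=\mu(x-ct,\theta)$ of \eqref{main} whose profile $\mu\in\mathcal C^2_b(\R\times\overline\Theta)$ is nonnegative and satisfies, uniformly in $\theta$,
\[
\liminf_{\xi\to-\infty}\mu(\xi,\theta)>0,\qquad\lim_{\xi\to+\infty}\mu(\xi,\theta)=0 .
\]
Its total density is $\nu(\xi)=\int_\Theta\mu(\xi,\theta)\,d\theta$.
\end{definition}

The possible speeds are read on the linearized equation. The function $e^{-s(x-ct)}Q_s(\theta)$ solves it when $c=c(s)$, where
\[
\alpha Q_s''+(\theta s^2-s\,c(s)+r)Q_s=0,\qquad Q_s'=0\ \text{on }\partial\Theta,\qquad Q_s>0,\qquad Q_s(\theta_{\max})=1 .
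\]
We set $c^*=\min_{s>0}c(s)$. For $c\ge c^*$ we denote by $\lambda$ the smallest positive solution of $c(\lambda)=c$, and we write $Q=Q_\lambda$. When $c=c^*$ we also write $\lambda=\lambda^*$. Our main Theorem holds for all $r$, $\alpha$ and $\Theta$ as above.

\begin{theorem}[{\bf Classification of the waves}]\label{wave}
A travelling wave of speed $c$ exists if and only if $c\ge c^*$, and it is then unique up to translation. After a translation it satisfies, for some $\delta>0$, as $\xi\to+\infty$,
\begin{equation}\label{tail}
e^{\lambda\xi}\mu(\xi,\theta)=
\begin{cases}Q(\theta)+O(e^{-\delta\xi})&\text{if }c>c^*,\\ \xi Q(\theta)+O(1)&\text{if }c=c^*.\end{cases}
\end{equation}
\end{theorem}

The method also applies to the Cauchy problem. Solutions are understood to be classical, and bounded on bounded time intervals.

\begin{theorem}[{\bf Global stability}]\label{stab}
Let $\mu$ be a wave of speed $c\geq c^*$. Let $n_0\ge0$ be bounded and continuous, with
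\[
\iint_{\R\times\Theta} e^{\lambda x}\big(\sqrt{n_0}-\sqrt\mu\big)^2\,dx\,d\theta<+\infty .
\]
Then $n(t,\xi+ct,\theta)\to\mu(\xi,\theta)$ as $t\to+\infty$, uniformly on $[-R,+\infty)\times\Theta$ for every $R$.
\end{theorem}

\begin{theorem}[{\bf Convergence to the minimal wave}]\label{conv}
Let $n_0\ge0$ belong to $\mathcal C^{2,\eta}_b(\R\times\overline\Theta)$ for some $\eta\in(0,1)$ and satisfy the Neumann condition. Assume that $n_0=0$ for large positive $x$, and that $\liminf_{x\to-\infty}\min_\theta n_0>0$. Let $\mu$ be the wave of speed $c^*$. There is a bounded function $m(t)$ such that
\[
n\Big(t,\xi+c^*t-\frac{3}{2\lambda^*}\log t+m(t),\theta\Big)\longrightarrow\mu(\xi,\theta)\qquad\text{as }t\to+\infty,
\]
uniformly on $[-R,+\infty)\times\Theta$ for every $R$.
\end{theorem}

\begin{remark}
We take from \cite[Theorem 3]{BC} the existence of a wave of speed $c^*$, and from \cite{BHR} the position of the front in Theorem \ref{conv}. We do not prove that $m(t)$ has a limit.
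\end{remark}

All three Theorems follow from the decay of a functional $\iint g\,(\sqrt n-\sqrt\mu)^2$. The general relative entropy principle \cite{MMP} suggests the weight $g=e^{\lambda\xi}Q(\theta)$, which solves the adjoint linearized equation. The competition term favours instead a weight independent of $\theta$, as in \cite{GG}. We show that it tolerates a ratio $\max_\theta g/\min_\theta g$ as large as $7+4\sqrt3$. This is enough when mutations are frequent. Otherwise $Q$ is too small at low motility, and the weight must be raised there. The mortality behind the front pays for this correction, provided that $\nu$ is controlled with explicit constants.

Section \ref{spec} collects the properties of the spectral problem. Section \ref{edge} contains the existence for $c>c^*$ and the expansion \eqref{tail}. We estimate $\nu$ in Section \ref{apriori} and build the weight in Section \ref{weight}. Theorems \ref{wave} and \ref{stab} are completed in Section \ref{unique}, and Theorem \ref{conv} in Section \ref{cauchy}. Two technical proofs are given in the Appendices.

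\section{The spectral problem.}\label{spec}

After rescaling $t$, $x$, $\theta$ and $n$, we assume from now on that $r=1$ and $\theta_{\max}=1$. The Neumann condition is implicit in all equations. In the frame $\xi=x-ct$, equation \eqref{main} reads $Pn=-\rho n$, where
\[
P=\partial_t-c\partial_\xi-\theta\partial_{\xi\xi}-\alpha\partial_{\theta\theta}-1 .
\]
On functions independent of time, the adjoint operator is $P^*=c\partial_\xi-\theta\partial_{\xi\xi}-\alpha\partial_{\theta\theta}-1$.

Let $p(s)$ be the principal eigenvalue of $T(s)=\alpha\partial_{\theta\theta}+\theta s^2-cs+1$. The eigenfunction is $Q_s$, and
\begin{equation}\label{exp}
P(e^{-s\xi}Q_s)=-p(s)e^{-s\xi}Q_s,\qquad P^*(e^{s\xi}Q_s)=-p(s)e^{s\xi}Q_s .
\end{equation}
The function $p$ is analytic, $p(0)=1$, and $p(s)=s(c(s)-c)$ for $s>0$. By the Rayleigh formula $p(s)-\theta_{\min}s^2$ is convex, so $p''>0$. Hence $p$ has a positive zero if and only if $c\ge c^*$. Its first zero $\lambda$ is simple if $c>c^*$ and double if $c=c^*$. In both cases $p'(\lambda)\le0$, that is
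\begin{equation}\label{group}
2\lambda\int_\Theta\theta Q^2\,d\theta\le c\int_\Theta Q^2\,d\theta .
\end{equation}
Since $Q''$ changes sign once, from positive to negative, $Q$ increases with $\theta$ and $Q\le1$.

We introduce
\[
\eps=(\alpha/\lambda^2)^{1/3},\qquad E=\lambda^2\eps,\qquad z=\frac{1-\theta}{\eps},\qquad b(\theta)=2\lambda\theta-c,\qquad b_1=b(1),
\]
and we define $z_0$ by $V(\theta):=\theta\lambda^2-c\lambda+1=E(z_0-z)$. Then $Q_{zz}=(z-z_0)Q$. Finally we set
\[
a_0=7-4\sqrt3,\qquad\text{so that}\quad a_0<0.0718,\quad\sqrt{a_0}<0.268 .
\]

\begin{proposition}[{\bf Concentrated eigenfunctions}]\label{airy}
Assume that $c\geq c^*$ and $Q(\theta_{\min})<a_0$. Then:
\begin{enumerate}
\item[(i)] $\eps<|\Theta|/3.4<1/3.4$, \ $1.01\le z_0\le1.02$ \ and \ $b_1\le1.4\lambda\eps$;
\item[(ii)] $c^2\ge2.8$, \ $\lambda\le1.07$, \ $E\le1/3$ \ and \ $c\lambda\le2-0.62\eps$;
\item[(iii)] $\sqrt Q\ge\min\big(0.4,\ 0.16(4.55-z)\big)$ for all $z$, and $1-0.51z^2\le Q\le1-z^2/4$ for $z\le1$.
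\end{enumerate}
\end{proposition}

The proof is a comparison with the Airy functions, see Appendix A.

\section{Existence of the waves and behaviour at the edge of the front.}\label{edge}

By reflection in $\theta$, as in \cite[Appendix A]{BC}, interior elliptic and parabolic estimates hold up to $\partial\Theta$. In particular, let $u(\xi,\theta)>0$ solve $Pu=qu$ with $q$ bounded. Then the values of $u$ on any set $(\xi-1,\xi+1)\times\Theta$ are uniformly comparable, and $|\nabla u|\le Cu$. This applies to every profile, which is positive by the strong maximum principle.

\subsection{Solving the problem in a slab when $c>c^*$.}

\begin{proposition}\label{exist}
For every $c>c^*$ there exists a travelling wave of speed $c$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{exist}}]
We use sub- and supersolutions in the manner of \cite{ACR}, as suggested in \cite[Remark 4]{BC}. Pick $s\in(\lambda,2\lambda)$ with $p(s)<0$. Let $\overline\mu=e^{-\lambda\xi}Q$ and $\underline\mu=(\overline\mu-Ke^{-s\xi}Q_s)_+$. For $K$ large, $\underline\mu$ vanishes on $\xi\le0$, and \eqref{exp} gives
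\[
(P+\nu)\underline\mu\le0\le(P+\nu)\overline\mu\qquad\text{whenever }0\le\nu(\xi)\le e^{-\lambda\xi}.
\]
Given such a continuous $\nu$, solve $(P+\nu)\mu=0$ in $(-R,R)\times\Theta$ with $\mu=\underline\mu$ at $\xi=\pm R$. The maximum principle holds because $\overline\mu>0$, so $\underline\mu\le\mu\le\overline\mu$. The Schauder theorem gives a fixed point of the compact map $\nu\mapsto\int\mu\,d\theta$. We call $\mu_R$ the corresponding solution.

We claim that $M_R=\max\mu_R$ stays bounded. Suppose that $M_R\to\infty$ along a sequence. The maximum is reached at a point $(\xi_R,\theta_R)$ with $-R<\xi_R<0$, where the equation gives $\nu_R(\xi_R)\le1$. Let $v_R=\mu_R(\xi_R+\cdot,\cdot)/M_R$, extended by zero on the left. Then
\[
Pv_R\le0,\qquad0\le v_R\le1,\qquad v_R(0,\theta_R)=1,\qquad\int_\Theta v_R(0,\theta)\,d\theta\to0 .
\]
By the Caccioppoli inequality, a subsequence converges weakly in $H^1_{loc}$ to a bounded subsolution $v$ with zero trace on $\{\xi=0\}$. A barrier on each side gives $v\le C|\xi|$. The local maximum estimate bounds $v_R(0,\theta_R)$ by a constant times the quadratic mean of $v_R$ on a disc of radius $\delta\le1$. In the limit we get $1\le C\delta$ for all small $\delta$, which is absurd.

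Letting $R\to\infty$, we obtain a bounded solution with $\underline\mu\le\mu\le\overline\mu$. By the Harnack inequality $\nu\le C\mu$. Take $0<m<\min(1/C,\min_\theta\mu(0,\theta))$ and $\delta>0$. At a negative minimum of $\mu-m(1+\delta\xi)$ on $[-1/\delta,0]\times\overline\Theta$, we would have $\nu<1$, $\mu_\xi>0$ and $\mu_{\xi\xi},\mu_{\theta\theta}\ge0$. This contradicts the equation. Letting $\delta\to0$ gives $\mu\ge m$ on $\xi\le0$.
\end{proof}

\subsection{Every profile decays at the linear rate.}

Let $u(\xi,\theta)>0$ be a bounded solution of $Pu=qu$, with $q$ bounded. We set
\[
m_s(\xi)=e^{s\xi}\int_\Theta uQ_s\,d\theta,\qquad J_s(\xi)=e^{s\xi}\int_\Theta\big(\theta u_\xi+(c-s\theta)u\big)Q_s\,d\theta .
\]
Then
\begin{equation}\label{flux}
J_s'=-e^{s\xi}\int_\Theta(p(s)+q)uQ_s\,d\theta,\qquad|J_s|\le Cm_s .
\end{equation}
The number $s_0=\sup\{s:\int_0^\infty m_s<\infty\}$ is nonnegative, and it is finite by the Harnack inequality.

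\begin{lemma}\label{rate}
One has $|p(s_0)|\le\limsup_{\xi\to+\infty}\sup_\theta|q|$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{rate}}]
Otherwise one of the functions $J=\pm J_{s_0}$ satisfies $J'\ge\delta m_{s_0}\ge\delta'|J|$ near $+\infty$, with $\delta,\delta'>0$. If $J$ becomes positive there, then $J$ and $m_{s_0}$ grow exponentially. If not, $J$ decays exponentially, and so does $\int_\xi^\infty m_{s_0}\le|J(\xi)|/\delta$. Both cases contradict the definition of $s_0$.
\end{proof}

The next Lemma is the classical Laplace transform argument in cylinders, see \cite{AN,BN}.

\begin{lemma}\label{laplace}
Let $c\ge c^*$, and let $u,F$ be bounded functions of $(\xi,\theta)$ with $Pu=-F$. Assume that $F=O(e^{-3\lambda\xi/2})$ and $u=O(e^{-s\xi})$ at $+\infty$, for all $s<\lambda$. Then $e^{\lambda\xi}u=AQ+O(e^{-\delta\xi})$ if $c>c^*$, and $e^{\lambda\xi}u=A\xi Q+O(1)$ if $c=c^*$. The constant $A$ is a positive multiple of $\iint e^{\lambda\xi}QF$.
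\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{laplace}}]
The transform $\hat u(s)=\int e^{s\xi}u\,d\xi$ satisfies $T(s)\hat u=\hat F$ for $0<\mathrm{Re}\,s<\lambda$, and $\hat F$ is analytic for $0<\mathrm{Re}\,s<3\lambda/2$. For real $s,\tau$,
\[
\mathrm{Re}\,\langle T(s+i\tau)\phi,\phi\rangle\le(p(s)-\theta_{\min}\tau^2)\|\phi\|^2_{L^2(\Theta)} .
\]
Thus the meromorphic family $T^{-1}$ is $O(\tau^{-2})$ for large $|\tau|$, and $\lambda$ is its only pole in a thin strip $|\mathrm{Re}\,s-\lambda|\le\delta$. Near $\lambda$ it equals $\Pi(s)/p(s)$ plus an analytic term, where $\Pi(s)$ is the spectral projection on $Q_s$. We move the inversion contour from $\mathrm{Re}\,s=\lambda-\delta$ to $\mathrm{Re}\,s=\lambda+\delta$, and get
\[
u=-\mathrm{Res}_{s=\lambda}\big(e^{-s\xi}T(s)^{-1}\hat F(s)\big)+O(e^{-(\lambda+\delta)\xi})\qquad\text{in }L^2(\Theta).
\]
Elliptic estimates make the error uniform in $\theta$. The residue has the stated form, since $p'(\lambda)<0$ if $c>c^*$, while $p'(\lambda)=0<p''(\lambda)$ if $c=c^*$.
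\end{proof}

\begin{proposition}\label{decay}
Every travelling wave satisfies $c\ge c^*$ and, after a translation, \eqref{tail}.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{decay}}]
Lemma \ref{rate} with $q=-\nu$ gives $p(s_0)=0$. Hence $c\ge c^*$ and $s_0\ge\lambda$. By \eqref{flux}, $J_\lambda$ increases from $J_\lambda(-\infty)=0$. So $m_\lambda$ is bounded away from zero at $+\infty$, and $s_0=\lambda$. By the Harnack inequality, Lemma \ref{laplace} applies with $F=\nu\mu$. It gives $A>0$, and a translation makes $A=1$.
\end{proof}

\section{Explicit a priori estimates on the total density.}\label{apriori}

The next Section requires constants that do not degenerate as $\alpha$ or $\theta_{\min}$ tends to zero, so the Harnack inequality is not enough. We follow instead the path of one individual. Let $\vartheta_t$ be the reflected Brownian motion in $\overline\Theta$ with generator $\alpha\partial_{\theta\theta}$. Let $dX_t=-c\,dt+\sqrt{2\vartheta_t}\,dB_t$, where $B$ is an independent Brownian motion. The generator of $(X,\vartheta)$ is
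\[
\cA=\theta\partial_{\xi\xi}-c\partial_\xi+\alpha\partial_{\theta\theta}=-P^*-1 .
\]

\begin{lemma}[{\bf Occupation estimate}]\label{occup}
Let $\sigma\ge0$ and $s_\pm=\frac12(\sqrt{c^2+4\sigma}\mp c)$. For every starting point $(\eta,\theta)$ and every $\psi\ge0$,
\[
\EE_{\eta,\theta}\int_0^\infty e^{-\sigma t}\psi(X_t)\,dt\le\frac2c\int_\R\psi(\xi)\min\big(e^{-s_+(\eta-\xi)},e^{s_-(\eta-\xi)}\big)\,d\xi .
\]
\end{lemma}

This is proved in Appendix B. Given a wave, we define a local average of $\nu$ and an envelope:
\[
N(\xi)=c\int_{-\infty}^\xi e^{c(\eta-\xi)}\nu(\eta)\,d\eta,\qquad W(\xi)=\frac2c\int_\R\min\big(1,e^{c(\eta-\xi)}\big)\nu(\eta)\,d\eta .
\]
They satisfy
\begin{equation}\label{NW}
N'=c(\nu-N),\qquad W'=-\frac2cN,\qquad W(-\infty)=+\infty,\qquad W(+\infty)=0 .
\end{equation}

\begin{proposition}[{\bf A priori estimates}]\label{bounds}
Any wave with $c^2\ge2.8$ satisfies
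\[
\nu\le\min(W,\,3.2),\qquad N\ge0.21\min(W,\,1/6).
\]
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{bounds}}]
Let $\psi(\xi)\ge0$ be bounded and integrable, and let $K$ be $0$, $1$ or $\nu$. Since $\cA^*\mu+(1-\nu)\mu=0$, the Duhamel formula gives
\begin{equation}\label{duh}
\int\nu\psi=\iint\mu\,\EE\big[e^{-\int_0^tK}\psi(X_t)\big]+\iint\mu\,(1-\nu+K)\,\EE\int_0^te^{-\int_0^{t'}K}\psi(X_{t'})\,dt' .
\end{equation}
The double integrals are over the starting point, and $K$ is evaluated along the path in the exponentials.

\step{1: Upper bounds.} The first term on the right tends to $0$ as $t\to\infty$. Indeed, the dual process drifts to $+\infty$, where $\mu$ vanishes. With $K=0$, Lemma \ref{occup} gives $\nu\le W$. With $K=1$ and $\nu(2-\nu)\le1$, it gives
\[
\nu\le\frac2c\Big(\frac1{s_+}+\frac1{s_-}\Big)=2\sqrt{1+4/c^2}\le3.2 .
\]

\step{2: A lower bound for $N$.} It suffices to work at $\xi=0$. We set
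\[
\psi(\eta)=ce^{c\eta}\mathbf 1_{\eta<0},\qquad\tau=\frac1c\int_0^\infty\nu,\qquad\widetilde N=\frac{2N}{c^2},\qquad\gamma=1-e^{-1},
\]
so that $N=\int\nu\psi$ and $W=2\tau+\widetilde N$. With $K=\nu$, \eqref{duh} gives
\begin{equation}\label{birth}
N\ge\iint_{\eta>0}\mu\ \EE\int_0^\infty e^{-\int_0^t\nu}\psi(X_t)\,dt .
\end{equation}
Define the $\mathcal C^1$ function
\[
\chi(\eta)=e^{c\eta}\ \ (c\eta\le-1),\qquad\chi(\eta)=(1-c\eta)e^{c\eta}-e^{-1}\ \ (-1\le c\eta\le0),\qquad\chi(\eta)=\gamma\ \ (\eta\ge0).
\]
It satisfies $\gamma e^{c\eta}\le\chi\le e^{c\eta}$ on $\eta\le0$. Since $0<\theta\le1$, we also have $0\le-\cA\chi\le c\psi$. As $X_t\to-\infty$, the It\^o formula gives $\chi=\EE\int_0^\infty(-\cA\chi)\,dt$.

In \eqref{birth} we replace $\psi$ by $-\cA\chi/c$ and use $e^{-y}\ge1-y$. By the Markov property, the term containing $y$ is $c^{-1}\EE\int_0^\infty\nu\chi(X_t)\,dt$. Lemma \ref{occup} bounds this expectation by $\frac2c\int\nu\chi\le2\gamma\tau+\widetilde N$. Therefore
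\begin{equation}\label{low}
N\ge\tau\big(\gamma-2\gamma\tau-\widetilde N\big).
\end{equation}

Suppose now that $N<0.21\min(W,1/6)$, so that $\widetilde N<0.15\min(W,1/6)$. If $W\le1/6$, then $\tau>0.425\,W$ and $2\gamma\tau+\widetilde N=\gamma W+(1-\gamma)\widetilde N\le0.115$. Then \eqref{low} gives $N\ge0.219\,W$, a contradiction.

Hence $W>1/6$, $N<0.035$, $\widetilde N<0.025$ and $\tau>0.07$. If $\tau\le0.4$, then \eqref{low} gives $N\ge\tau(0.607-1.265\tau)\ge0.036$, again a contradiction.

\step{3: The case $\tau>0.4$.} Choose $\eta_1>0$ with $\frac1c\int_0^{\eta_1}\nu=0.4$. Beyond $\eta_1$ we only use $\nu\le3.2$. Let $s=3.2/c^2\le8/7$, and
\[
\chi_1=\chi-\frac{\gamma s}{1+s}e^{c(\eta-\eta_1)}\ \ (\eta\le\eta_1),\qquad\chi_1=\frac{\gamma}{1+s}e^{-sc(\eta-\eta_1)}\ \ (\eta\ge\eta_1).
\]
This function is positive and $\mathcal C^1$, and $\chi_1\ge0.29$ on $[0,\eta_1]$. Put $\psi_1=(-\cA\chi_1)_+$ and $K_1=(\cA\chi_1)_+/\chi_1$. Then $\psi_1\le c\psi$, the function $K_1$ is bounded, and $K_1\ge3.2$ on $\eta>\eta_1$. Moreover $\chi_1=\EE\int_0^\infty e^{-\int_0^tK_1}\psi_1\,dt$.

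In \eqref{birth} we keep the starting points in $(0,\eta_1)$ and bound $\nu$ by $K_1+\nu\mathbf 1_{\eta<\eta_1}$. To the second part of this rate we apply $e^{-y}\ge(2-y)/e$. With $I=\frac1c\int_0^{\eta_1}\nu\chi_1\ge0.116$, the computation of Step 2 gives
\[
N\ge e^{-1}\big(2I-0.4(2I+\widetilde N)\big)\ge0.047 .
\]
This last contradiction proves the Proposition.
\end{proof}

\section{Construction of the weight.}\label{weight}

\subsection{An inequality for the competition term.}

Norms and scalar products in the next Lemma are those of $L^2(\Theta)$.

\begin{lemma}\label{algebra}
Let $(k,a)=(1,a_0)$ or $(25/36,1/9)$, so that $(1+a)^2=16ka$. Let $0\le g(\theta)\le M$, and
\[
\omega=kg+\sqrt{kM}\big(\sqrt{aM}-\sqrt g\big)_+ .
\]
Then for all nonzero $u,v\in L^2(\Theta)$,
\begin{equation}\label{alg}
\|v\|^2\int_\Theta\omega\,(u-v)^2\,d\theta+\big(\|u\|^2-\|v\|^2\big)\int_\Theta g\,u(u-v)\,d\theta\ge0 .
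\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{algebra}}]
We may assume that $M=1$ and $\|v\|=1$. Set $d=u-v$, $\varrho=\|u\|^2$ and $h=\varrho-1$. Note that $2\langle u,d\rangle=h+\|d\|^2$. For any constant $\bar g>0$, the Young inequality gives
\[
h\langle gu,d\rangle=\frac{\bar g}2\big(h^2+h\|d\|^2\big)+h\langle u,(g-\bar g)d\rangle\ge\frac{\bar gh}{2}\|d\|^2-\frac{\varrho}{2\bar g}\|(g-\bar g)d\|^2 .
\]
Writing $\bar g=\varrho/(2q)$, we deduce
\[
k\int gd^2+h\langle gu,d\rangle\ge\int\Big((k+\varrho)g-qg^2-\frac{\varrho}{4q}\Big)d^2 .
\]
We choose for $q$ the larger root of $q+\varrho/(4q)=k+\varrho$. It exists because $(k+\varrho)^2\ge4k\varrho\ge\varrho$. The bracket then equals $q(1-g)(g-a')$, with $a'=\varrho/(4q^2)\le1$. Since $(1+a')^2/a'=4(k+\varrho)^2/\varrho\ge16k$, we have $a'\le a$.

The bracket is nonnegative where $g\geq a'$. The equation for $q$ also reads $qa'=\frac{1+a'}4-\frac k{4q}$. Hence, where $g<a'$,
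\[
q(1-g)(a'-g)\le\frac{1+a}4-\frac k{4q}-qg\le\sqrt{ka}-\sqrt{kg}.\qedhere
\]
\end{proof}

\subsection{A weight exists for all values of the parameters.}

Differential inequalities for $g$ are understood against nonnegative test functions satisfying the Neumann condition. A lower bound on $P^*g$ thus allows concave kinks, and a nonnegative outward derivative on $\partial\Theta$.

\begin{proposition}[{\bf The weight}]\label{g}
Let $\mu$ be a wave. After a translation of $\mu$, there are functions $g$ and $\omega$ on $\R\times\Theta$ such that:
\begin{enumerate}
\item[(i)] $g$ is locally Lipschitz and positive up to the boundary, $g\le e^{\lambda\xi}$, and $|g_\xi|\le Cg$;
\item[(ii)] for $\xi>0$ one has $P^*g\ge0$ and $g=e^{\lambda\xi}\big(Q+\frac19e^{-\kappa\xi}U\big)$, with $\kappa>0$ and $U$ a Lipschitz function of $\theta$;
\item[(iii)] $P^*g+\nu g\ge\nu\omega$, and the pair $(g(\xi,\cdot),\omega(\xi,\cdot))$ satisfies \eqref{alg} for every $\xi$.
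\end{enumerate}
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{g}}]
If $Q(\theta_{\min})\ge a_0$, we take $g=\omega=e^{\lambda\xi}Q$ and apply Lemma \ref{algebra} with $k=1$. We now assume that $Q(\theta_{\min})<a_0$, so that Propositions \ref{airy} and \ref{bounds} apply. We write $g=e^{\lambda\xi}G$. Then $P^*g=-e^{\lambda\xi}\cL G$, with
\[
\cL=\theta\partial_{\xi\xi}+b\,\partial_\xi+\alpha\partial_{\theta\theta}+V .
\]
Set $f=11/36$. By the two cases of Lemma \ref{algebra}, property (iii) holds if $G$ has a concave kink at $\xi=0$ and
\begin{align}
&G\le1,\qquad-\cL G\ge\nu\,(0.268-\sqrt G)_+&&\text{for }\xi>0,\label{front}\\
&\max_\theta G\le9\min_\theta G,\qquad\cL G\le f\nu G&&\text{for }\xi<0.\label{back}
\end{align}

\step{0: Choice of $\kappa$ and of the origin.} We seek $\kappa=\delta\lambda$ and $\beta=1-\delta$ such that
\begin{equation}\label{kappa}
z_0+\frac{\kappa(\kappa-b_1)}{E}=1.2\,\beta^{4/3}.
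\end{equation}
At $\delta=0$ the left side is the smaller one. By Proposition \ref{airy} it is always at least $1.01+\delta^2/\eps-1.4\delta$. At $\delta=0.22$ this exceeds $0.866$, whereas the right side is less than $0.862$. So there is a solution with $0<\delta<0.22$. In particular $\beta^{2/3}\ge0.847$ and $\beta^{4/3}\ge0.717$.

The function $1.2(1-\delta)^{4/3}+1.4\delta$ decreases on $[0,0.22]$, so $\delta^2\le0.19\eps$. If $\delta\le0.2$, then $c\kappa=\delta c\lambda\le0.4$. If $\delta>0.2$, then $\eps>0.21$ and $c\lambda\le1.87$. In both cases
\begin{equation}\label{kappa2}
\kappa^2\le0.19E,\qquad c\kappa\le0.42 .
\end{equation}
We translate the wave so that $W(0)=E/2\le1/6$. By Proposition \ref{bounds} and \eqref{NW}, $W'\le-\kappa W$ on $\xi\ge0$. Therefore
\begin{equation}\label{nu}
\nu\le\frac E2e^{-\kappa\xi}\quad\text{for }\xi\ge0,\qquad\qquad\frac E{10}\le N\le3.2\quad\text{for }\xi\le0 .
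\end{equation}

\step{1: The corrector $U$.} We use the variable $\zeta=\beta^{2/3}z$. The function $V-\kappa b+\kappa^2\theta$ is affine in $z$ with slope $-\beta^2E$. By \eqref{kappa} it equals $E\beta^{4/3}(1.2-\zeta)$. Hence
\begin{equation}\label{LU}
-\cL\big(e^{-\kappa\xi}U(\zeta)\big)=E\beta^{4/3}e^{-\kappa\xi}\,\Sigma,\qquad\Sigma:=(\zeta-1.2)U-U'' .
\end{equation}
Let $Z$ solve $Z''=(\zeta-1.2)Z$, with $Z(0)=1$ and $Z'(0)=0$. Its Taylor coefficients obey $(j+1)(j+2)Z_{j+2}=Z_{j-1}-1.2Z_j$. Summing the series gives
\[
-0.278<Z(2.4)<-0.277,\qquad-0.662<Z'(2.4)<-0.661 .
\]
On $[0,1.2]$, $Z$ is concave and $Z\ge1-0.6\zeta^2$. It keeps decreasing until it vanishes, since otherwise it would stay positive. It is negative afterwards.

We set $U=-Z$ on $[0,2.4]$. For $\zeta\ge2.4$, we let $U$ be the minimum of $1$ and of the tangent to $-Z$ at $2.4$. By Proposition \ref{airy}(i), the point $\theta_{\min}$ lies in $\zeta>2.4$. So the outward derivative of $U$ on $\partial\Theta$ is nonnegative. Since $-Z$ is convex where it is positive,
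\begin{equation}\label{Ulow}
U\ge\min\big(1,\ 0.276+0.66(\zeta-2.4)\big)>0\qquad\text{for }\zeta\ge2 .
\end{equation}
We have $\Sigma=0$ for $\zeta<2.4$, and $\Sigma\ge(\zeta-1.2)U$ beyond. With \eqref{Ulow}, this gives
\begin{equation}\label{Sigma}
\Sigma\ge\min\big(1.7,\ 1.2(\zeta-2.4)_+\big).
\end{equation}

We claim that the ratio $\varpi=-U/Q$ satisfies
\begin{equation}\label{ratio}
\varpi\le1.05\ \text{ on }\Theta,\qquad\varpi\ge1\ \text{ where }b\ge\kappa\theta .
\end{equation}
Define $z_2$ by $(1-\beta^2)z_2=z_0-1.2\beta^{4/3}$. As long as $Z>0$,
\[
(Q^2\varpi_z)_z=\frac{\kappa(b-\kappa\theta)}{E}\,QZ=(1-\beta^2)(z_2-z)\,QZ,\qquad\varpi(0)=1,\quad\varpi_z(0)=0 .
\]
This proves the second claim, and also the first one if $z_2\le0$. Assume that $z_2>0$. We have
\begin{equation}\label{z2}
\frac{\kappa(b_1-\kappa)}E=(1-\beta^2)z_2\le0.16,\qquad z_2\le0.42 .
\end{equation}
The second bound holds because $1.02-1.2\beta^{4/3}-0.42(1-\beta^2)$ decreases in $\beta$ and is negative at $\beta=0.78$. As $QZ$ decreases, we may replace it by its value at $z_2$ in the equation above to get an upper bound. This gives $Q^2\varpi_z\le(1-\beta^2)z(z_2-z/2)_+$. Hence
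\[
\varpi\le1+\frac{2(1-\beta^2)z_2^3}{3\,Q|_{z=0.84}^2}\le1+\frac{2\cdot0.16\cdot0.42^2}{3\cdot0.64^2}<1.05 .
\]

\step{2: The profile at $\xi=0$.} We show that $G_0=Q+U/9$ satisfies
\begin{equation}\label{G0}
8/81\le G_0\le8/9 .
\end{equation}
The upper bound means $1+U\le9(1-Q)$. For $z\le1$ we have $1+U\le0.6z^2$ and $1-Q\ge z^2/4$. For $z\ge1$ we have $1+U\le2$ and $1-Q\ge1/4$.

We turn to the lower bound. If $\zeta\le2$, then $z\le2.37$ and $Q\ge0.12$, so $G_0\ge(1-1.05/9)Q>0.1$. If $\zeta\ge2$, put $s=4.55-z$. Then \eqref{Ulow} and $\zeta\geq0.847z$ give $U=1$ when $s\le0$, and $U\ge\min(1,1.235-0.56s)$ when $s\geq0$. The bound is clear if $U=1$. It is also clear if $s\ge2.5$, since then $Q\ge0.16$. In the remaining case,
\[
G_0\ge0.0256s^2+\frac{1.235-0.56s}9\ge0.099>\frac8{81}.
\]

\step{3: Ahead of the front.} For $\xi\ge0$ we take $G=Q+\frac19e^{-\kappa\xi}U$. It lies between $Q$ and $G_0$, so $0<G\le1$. If $\zeta\le2$, then $G>0.1>0.268^2$. If $\zeta\ge2$, then $G\ge Q$. By Proposition \ref{airy}(iii), in all cases
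\[
(0.268-\sqrt G)_+\le\min\big(0.268,\ 0.19(\zeta-2.4)_+\big)\le\Sigma/6.3,
\]
where we used \eqref{Sigma}. Since $\cL Q=0$ and $6.3\,\beta^{4/3}/9\ge1/2$, inequality \eqref{front} follows from \eqref{LU} and \eqref{nu}.

\step{4: Behind the front.} The logarithmic derivative of $G$ at $\xi=0^+$ is $y_0(\theta)=\kappa\varpi/(9-\varpi)$. Set $y_1=2\kappa/15$. By \eqref{ratio},
\begin{equation}\label{y0}
y_0\le y_1\ \text{ on }\Theta,\qquad y_1-y_0\le\kappa/120\ \text{ where }b\ge\kappa\theta .
\end{equation}
At $\xi=0^+$, the inequality $\cL G\le0$ reads $\alpha\partial_{\theta\theta}G_0+VG_0\le(\kappa\theta-b)y_0G_0$.

For $\xi\le0$ we take
\[
G=G_0(\theta)\exp\Big(\int_0^\xi y\Big),\qquad y=y_1+\Delta,\qquad\Delta=\frac fc\Big(N-\frac E{10}\Big).
\]
By \eqref{nu}, $0\le\Delta\le0.6$. Thus $G\leq1$, and the kink at $\xi=0$ is concave. The first condition in \eqref{back} follows from \eqref{G0}.

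For the second one, \eqref{NW} gives $y'=f\nu-fE/10-c\Delta$. Also $b/\theta=2\lambda-c/\theta\le b_1$. Therefore
\begin{align*}
\frac{\cL G}{\theta G}&\le y'+y^2+\frac b\theta\,y+\Big(\kappa-\frac b\theta\Big)y_0\\
&\le f\nu-\frac{fE}{10}+\Delta\,(2y_1+\Delta+b_1-c)+y_1^2+\kappa y_1+\Big(\frac b\theta-\kappa\Big)(y_1-y_0).
\end{align*}
The term in $\Delta$ is nonpositive, because $2y_1\le0.07$, $b_1\le0.45$ and $c\ge1.6$. By \eqref{kappa2}, \eqref{z2} and \eqref{y0}, the last three terms add up to at most
\[
\frac{34}{225}\kappa^2+\frac{\kappa(b_1-\kappa)_+}{120}\le\Big(\frac{34\cdot0.19}{225}+\frac{0.16}{120}\Big)E<0.0301E<\frac{fE}{10}.
\]
So $\cL G\le\theta f\nu G\le f\nu G$. This proves \eqref{back}. Properties (i) and (ii) hold by construction.
\end{proof}

\section{The profile is unique and stable.}\label{unique}

Fix a wave $\mu$ and its weight $g$. Let $n>0$ solve $Pn=-\rho n$. We set
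\[
H=(\sqrt n-\sqrt\mu)^2,\qquad w=(n/\mu)^{1/4},\qquad\cD=8\mu\,(\theta w_\xi^2+\alpha w_\theta^2).
\]
The chain rule gives
\begin{equation}\label{H}
PH+\cD=-\nu H-(\rho-\nu)\sqrt n\,(\sqrt n-\sqrt\mu).
\end{equation}
We multiply by $\varphi g$, where $\varphi(\xi)\ge0$ is a smooth cut-off function, and integrate. We then use Proposition \ref{g}(iii), with $u=\sqrt n$ and $v=\sqrt\mu$ in \eqref{alg}. This yields
\begin{equation}\label{entropy}
\frac d{dt}\iint\varphi gH+\iint\varphi g\cD\le\iint\big(\varphi P^*g-P^*(\varphi g)\big)H\le C\iint(|\varphi'|+|\varphi''|)\,gH .
\end{equation}
No cut-off is needed at $-\infty$, since $g\le e^{\lambda\xi}$ and $H$ is bounded.

\begin{proof}[{\bf Proof of Theorem \ref{wave}}]
By \cite[Theorem 3]{BC} and Propositions \ref{exist} and \ref{decay}, only uniqueness remains. Let $n$ be a second profile with the same speed as $\mu$. By \eqref{tail}, we can translate it so that $n$ and $\mu$ have the same leading term at $+\infty$. Then $gH\le e^{\lambda\xi}(n-\mu)^2/\mu=O(1/\xi)$.

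Take $\varphi=\varphi_0(\xi-R)$ in \eqref{entropy}, with $\varphi_0=1$ on $(-\infty,0]$ and $\varphi_0=0$ on $[1,\infty)$. The time derivative vanishes, and the right side tends to $0$ as $R\to\infty$. Hence $\cD=0$ and $n/\mu$ is constant. Its limit at $+\infty$ is $1$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{stab}}]
Let $\cE(t)=\iint gH$, so that $\cE(0)<\infty$. Take $\varphi=(1+e^{2\lambda(\xi-R)})^{-1}$ in \eqref{entropy}. Since $|\varphi'|+|\varphi''|\le C\varphi$, the Gronwall lemma and the limit $R\to\infty$ give $\cE(t)\le e^{Ct}\cE(0)$. Dominated convergence in \eqref{entropy} then gives
\[
\cE(t)+\int_0^t\iint g\cD\le\cE(0).
\]

We have $n\le2\mu+2H$ and $Pn\le0$. By the local maximum estimate, $n\le C_R(\mu+e^{-\lambda\xi})$ for $t\ge1$ and $\xi\ge-R$. By parabolic regularity, any sequence $t_j\to\infty$ has a subsequence along which $n(t_j+\cdot)$ converges locally uniformly. Since the dissipation is integrable in time, the limit of $w$ depends only on $t$. The Fatou lemma gives $(w^2-1)^2\iint g\mu\le\cE(0)$ for this limit. But $\iint g\mu=+\infty$ by \eqref{tail}, so the limit is $1$. The bound on $n$ makes the convergence uniform on half-lines.
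\end{proof}

\section{Convergence to the wave of minimal speed $c^*$.}\label{cauchy}

In this Section $c=c^*$. As for the scalar Fisher-KPP equation \cite{HNRR}, we reduce the convergence to a Liouville property for entire solutions. The functional of Section \ref{unique} takes the place of the sliding method.

\begin{proposition}[{\bf Entire solutions}]\label{liouville}
Let $n>0$ be a bounded solution of $Pn=-\rho n$ for all $t\in\R$. Assume that $\liminf_{\xi\to-\infty}n>0$ and $\lim_{\xi\to+\infty}n=0$, uniformly in $(t,\theta)$. Then $n$ is independent of $t$, and is a translate of $\mu$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{liouville}}]
We first identify the tail of $n$, and then show that the dissipation vanishes.

\step{1: Exponential decay.} Fix $s\in(0,\lambda)$ and $\delta=p(s)/4$. For $t_0\in\R$, let $u=\int n(t)/\cosh(\delta(t-t_0))\,dt$. Then $Pu=qu$ with $|q|\le\delta+\sup_t\rho$. So $|q|\le2\delta$ on some half-line $\xi\ge\xi_1$ independent of $t_0$.

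Since $p\ge4\delta$ on $[0,s]$, Lemma \ref{rate} gives $s_0>s$. By \eqref{flux}, $2\delta\int_{\xi_1}^\infty m_s\le J_s(\xi_1)$, which is bounded uniformly in $t_0$. As $Pn\le0$, the local maximum estimate gives $n\le C_se^{-s\xi}$ for all $t$.

\step{2: The tail is independent of time.} By Step 1, $\rho n\le Ce^{-3\lambda\xi/2}$. Since $p(3\lambda/2)>0$, the function $K'e^{-\lambda\xi}Q-Ke^{-3\lambda\xi/2}Q_{3\lambda/2}$ is a barrier for this source when $K'\gg K\gg1$. By exhaustion with bounded domains, we obtain a solution $n_1=O(e^{-\lambda\xi})$ of $Pn_1=-\rho n$ on $\{t\in\R,\ \xi>0\}$, with $n_1=n$ at $\xi=0$.

For $s\in(0,\lambda)$, the function $v=e^{s\xi}(n-n_1)$ is bounded in $L^2(\R^+\times\Theta)$, uniformly in $t\in\R$. It solves
\[
\partial_tv=\mathcal Mv:=\theta v_{\xi\xi}+(c-2s\theta)v_\xi+T(s)v,\qquad v|_{\xi=0}=0 .
\]
For $\|\phi\|=1$ we have $\mathrm{Re}\langle\mathcal M\phi,\phi\rangle\le p(s)-\theta_{\min}\|\phi_\xi\|^2$ and $|\mathrm{Im}\langle\mathcal M\phi,\phi\rangle|\le C\|\phi_\xi\|$. So $i\tau-\mathcal M$ is invertible when $\tau^2>Cp(s)$, with $C$ independent of $s$. The Fourier transform in time of $n-n_1$ is therefore supported in $\{\tau^2\le Cp(s)\}$. Letting $s\to\lambda$, its support reduces to $\{0\}$. Being bounded, $n-n_1$ is independent of $t$.

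We cut off $n-n_1$ near $\xi=0$ and apply Lemma \ref{laplace}. It gives $e^{\lambda\xi}n=A\xi Q+O(1)$, uniformly in $t$. A limit $\bar n$ of averages of $n$ over long time intervals has the same expansion. It solves $P\bar n=-F$ with $F\ge0$ and $F\not\equiv0$, so $A>0$ by Lemma \ref{laplace}. After a translation of $n$, we thus have
\begin{equation}\label{close}
|w-1|\le C/\xi,\qquad gH\le C|w-1|,\qquad g\mu\ge\xi/C\qquad\text{for }\xi\ge1 .
\end{equation}

\step{3: A cut-off at the diffusive scale.} Let $\tilde\xi=\xi+\partial_s\log Q_s|_{s=\lambda}$. It satisfies the Neumann condition. Since $p(\lambda)=p'(\lambda)=0$, differentiating \eqref{exp} gives $P^*(\tilde\xi e^{\lambda\xi}Q)=0$.

Take $\varphi=\varphi_0(\tilde\xi/R-2)$, with $0\le\varphi_0\le1$ as in Section \ref{unique}. For large $R$, $\varphi=1$ on $\xi\le R$ and $\varphi=0$ on $\xi\ge4R$. By Proposition \ref{g}(ii) and the identity above, $|P^*(\varphi g)-\varphi P^*g|\le Cg/R^2$.

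In the zone $R\le\xi\le4R$, the cut-off depends on $\theta$ and we cannot use \eqref{alg}. There, however, $P^*g\ge0$, and the integral in $\theta$ of the modulus of the right side of \eqref{H} is at most $Ce^{-\lambda R/2}\int H\,d\theta$. By \eqref{close}, the integral of $gH$ over this zone is bounded. Setting $\cE_R=\iint\varphi gH$ and $D_R=\iint_{\xi<R}g\cD$, we obtain
\begin{equation}\label{ER}
\cE_R'+D_R\le C/R^2 .
\end{equation}

Let $K\ge4$ and $1\le\xi\le4R$. We integrate $w_\xi$ from $\xi$ to $KR$. By \eqref{close} and the Cauchy-Schwarz inequality,
\[
\|w(t,\xi,\cdot)-1\|_{L^2(\Theta)}\le\frac C{KR}+C\Big(D_{KR}\log\frac{KR}\xi\Big)^{1/2}.
\]
Integrating in $\xi$, we get, with $C$ independent of $K$, $R$ and $t$,
\begin{equation}\label{hardy}
\cE_R\le\iint_{\xi<1}gH+\frac CK+CKR\sqrt{D_{KR}} .
\end{equation}

\step{4: The dissipation vanishes.} Let $I(R)=1+\int_{-R^2}^{R^2}D_R\,dt$. By \eqref{close} we have $\cE_R\le C\log R$, so \eqref{ER} gives $I(R)\le C\log R$. There is a time in $[-2R^2,-R^2]$ at which $R^2D_{4R}\le I(4R)$. We integrate \eqref{ER} from that time and use \eqref{hardy} with $K=4$. This gives $I(R)\le C\sqrt{I(4R)}$. By iteration, $I(R)\le C^2I(4^jR)^{2^{-j}}$, which tends to $C^2$ as $j\to\infty$. Hence $\int_\R D_\infty\,dt<\infty$.

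We can now pick $t_j\to-\infty$ with $|t_j|D_\infty(t_j)\to0$. Then $\nabla w(t_j)\to0$ in $L^2_{loc}$, so $w(t_j)\to1$ in $L^2_{loc}$ by \eqref{close}. Since $gH\le Ce^{\lambda\xi}$, the first term in \eqref{hardy} tends to $0$ at these times. Take $R=K|t_j|^{1/2}$, integrate \eqref{ER} over $(t_j,|t_j|)$, and let $j\to\infty$. We find $\int_\R D_\infty\,dt\le C/K$ for every $K\ge4$. Thus $\cD=0$, and $w=1$ by \eqref{close}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{conv}}]
Let $x(t)=c^*t-\frac3{2\lambda^*}\log t$. The solution is globally bounded by \cite[Theorem 1.1]{T}. By \cite[Theorem 1.1]{BHR}, there is $m_0>0$ with the following property: for each $\delta\in(0,m_0)$ there is $C_\delta$ such that
\[
\liminf_{t\to\infty}\ \inf_{x\le x(t)-C_\delta,\ \theta}n\ge m_0-\delta,\qquad\limsup_{t\to\infty}\ \sup_{x\ge x(t)+C_\delta,\ \theta}n\le\delta .
\]
Let $t_j\to\infty$. Up to a subsequence, $n(t_j+t,x(t_j)+c^*t+\xi,\theta)$ converges locally uniformly. Since $x(t_j+t)-x(t_j)\to c^*t$, the limit satisfies the assumptions of Proposition \ref{liouville}. So it is a translate of $\mu$. The two bounds above confine the shift to a fixed compact interval, and make the convergence at $t=0$ uniform on half-lines. It remains to choose $m(t)$ in that interval so as to minimize $\sup_{\xi,\theta}\min(1,e^\xi)\,|n(t,\xi+x(t)+m,\theta)-\mu(\xi,\theta)|$.
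\end{proof}

\section*{Appendix A: Bounds on the concentrated eigenfunction.}

Let $-a_1$ be the first zero of $\Ai'$. We use the following rounded values, which come from the power series or the tables in \cite[Chapter 10]{AS}:
\begin{gather*}
a_1=1.01879,\quad\Ai(-a_1)=0.53566,\quad\Ai'(-1.01)=-0.0048,\quad\Ai'(-1)=-0.0102,\\
\Ai'(1.5)=-0.0974,\quad\Ai(2.3)=0.021832,\quad\Ai'(2.3)=-0.035173,\quad\Bi'(2.4)=7.94 .
\end{gather*}
We also use that $0.59<\Bi'<0.6$ on $[-a_1,-1]$.

\begin{proof}[{\bf Proof of Proposition \ref{airy}}]
We view $Q$ as a function of $z\in[0,L]$, where $L=|\Theta|/\eps$. It decreases, $Q(0)=1$, $Q'(0)=Q'(L)=0$ and $0<z_0<L$. Let $Q_\infty(z)=\Ai(z-a_1)/\Ai(-a_1)$. The Wronskian $Q'Q_\infty-QQ_\infty'$ vanishes at $0$, is positive at $L$, and has derivative $(a_1-z_0)QQ_\infty$. Hence $z_0<a_1$ and $Q\ge Q_\infty$.

The identity $\Ai'(y)^2-y\Ai(y)^2=\int_y^\infty\Ai^2$ gives $-\Ai'\ge\sqrt y\,\Ai$ for $y\geq0$. So $2y\Ai^2-\Ai'^2$, whose derivative is $2\Ai(\Ai+y\Ai')$, decreases to $0$ on $[1,\infty)$. This means that $\sqrt{\Ai}$ is convex there. Its tangent at $2.3$ gives $\sqrt{Q_\infty}\ge0.16(4.55-z)$ for $z\ge2.05$. Since $Q_\infty$ decreases, the first bound of (iii) follows.

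Set $q=Q(L)<0.0718$ and $Y=L-z_0$. The bound just proved gives $L>2.87$, so $Y>1.5$. The Wronskians of $Q$ with $\Ai(\cdot-z_0)$ and $\Bi(\cdot-z_0)$ are constant, whence
\[
\Ai'(-z_0)=q\,\Ai'(Y),\qquad\Bi'(-z_0)=q\,\Bi'(Y).
\]
The first relation gives $|\Ai'(-z_0)|<0.008$, so $z_0>1$. The second one then gives $\Bi'(Y)>8.2$, so $Y>2.4$ and $L>3.4$. Returning to the first one, $|\Ai'(-z_0)|<0.003$, so $z_0>1.01$.

Since $y/\Bi'(y)$ decreases for $y\ge2.4$, we have $Yq\le0.182$ and $Yq^2\le0.014$. With $y=z-z_0$, the functions $yQ^2-Q'^2$ and $y^2Q^2-yQ'^2+QQ'$ have derivatives $Q^2$ and $3yQ^2$. Therefore
\[
\frac{\int zQ^2}{\int Q^2}=z_0-\frac{z_0^2-Y^2q^2}{3(z_0+Yq^2)}\le\frac{2z_0+0.05}3\le0.7 .
\]
By \eqref{group}, $b_1\le1.4\lambda\eps$. This completes (i).

By the definition of $z_0$, $c\lambda=1+\lambda^2(1-\eps z_0)$. Hence $c^2\ge4(1-\eps z_0)\ge2.8$. Combined with $c\ge2\lambda-1.4\lambda\eps$, the same relation gives $\lambda^2\le(1-0.39\eps)^{-1}$. The other bounds in (ii) follow.

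Finally, $Q''\ge-1.02$ gives $Q\ge1-0.51z^2$. On $[0,1]$ we deduce $-Q''\ge(1-z)(1-0.51z^2)$, and so $1-Q\ge(\frac13-\frac{0.51}{30})z^2\ge z^2/4$.
\end{proof}

\section*{Appendix B: Proof of the occupation estimate.}

\begin{proof}[{\bf Proof of Lemma \ref{occup}}]
Let $S_t=\int_0^t\vartheta$. Conditionally on $\vartheta$, the variable $X_t$ is Gaussian with mean $\eta-ct$ and variance $2S_t$. The discounted occupation measure thus has the density
\[
\Gamma_\sigma(\eta,\theta;\xi)=\EE_\theta\int_0^\infty\frac{e^{-\sigma t}}{\sqrt{4\pi S_t}}\exp\Big(-\frac{(\eta-ct-\xi)^2}{4S_t}\Big)dt .
\]
It is continuous in $\xi$, uniformly in $\theta$, because $\theta_{\min}t\le S_t\le t$.

We first bound it at $\xi=\eta$. For $K\ge1$, the process $\tilde\vartheta_t=K^{-1/2}\vartheta_{Kt}$ is a reflected Brownian motion with the same diffusivity as $\vartheta$. Its starting point and its two barriers are lower than those of $\vartheta$. When both are driven by the same noise, the reflection terms can only decrease $(\tilde\vartheta-\vartheta)_+^2$, so $\tilde\vartheta\le\vartheta$. Hence $S_{Kt}$ is stochastically smaller than $K^{3/2}S_t$.

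Let $S(t,q)$ be the quantile of order $q\in(0,1)$ of $S_t$, and let $y(t,q)=ct/\sqrt{2S(t,q)}$. We have just shown that $y(Kt,q)\ge K^{1/4}y(t,q)$. So the image of the measure $dt/t$ under $y(\cdot,q)$ is at most $4\,dy/y$, and
\[
\Gamma_\sigma(\eta,\theta;\eta)\le\frac1c\int_0^1\int_0^\infty\frac{ye^{-y^2/2}}{\sqrt{2\pi}}\,\frac{dt}t\,dq\le\frac4c\int_0^\infty\frac{e^{-y^2/2}}{\sqrt{2\pi}}\,dy=\frac2c .
\]

For $\xi\ne\eta$, let $t_\xi$ be the hitting time of $\xi$. The strong Markov property gives $\Gamma_\sigma(\eta,\theta;\xi)\le\frac2c\,\EE[e^{-\sigma t_\xi};\,t_\xi<\infty]$. Since $\theta\le1$, both $e^{-\sigma t-s_+(X_t-\xi)}$ and $e^{-\sigma t+s_-(X_t-\xi)}$ are positive supermartingales. Optional stopping bounds the last expectation by $\min(e^{-s_+(\eta-\xi)},e^{s_-(\eta-\xi)})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} M. Abramowitz, I. A. Stegun, \emph{Handbook of Mathematical Functions}, National Bureau of Standards, 1964.
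\bibitem{AN} S. Agmon, L. Nirenberg, Properties of solutions of ordinary differential equations in Banach space, \emph{Comm. Pure Appl. Math.} 16 (1963).
\bibitem{ACR} M. Alfaro, J. Coville, G. Raoul, Travelling waves in a nonlocal reaction-diffusion equation as a model for a population structured by a space variable and a phenotypical trait, \emph{Comm. Partial Differential Equations} 38 (2013).
\bibitem{BCMV} O. B\'enichou, V. Calvez, N. Meunier, R. Voituriez, Front acceleration by dynamic selection in Fisher population waves, \emph{Phys. Rev. E} 86 (2012).
\bibitem{BJS} H. Berestycki, T. Jin, L. Silvestre, Propagation in a non local reaction diffusion equation with spatial and genetic trait structure, \emph{Nonlinearity} 29 (2016).
\bibitem{BN} H. Berestycki, L. Nirenberg, Travelling fronts in cylinders, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 9 (1992).
\bibitem{BC} E. Bouin, V. Calvez, Travelling waves for the cane toads equation with bounded traits, \emph{Nonlinearity} 27 (2014); arXiv:1309.4755.
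\bibitem{BHR} E. Bouin, C. Henderson, L. Ryzhik, The Bramson logarithmic delay in the cane toads equations, \emph{Quart. Appl. Math.} 75 (2017); arXiv:1610.03285.
\bibitem{G1} L. Girardin, Non-cooperative Fisher-KPP systems: traveling waves and long-time behavior, \emph{Nonlinearity} 31 (2018).
\bibitem{G2} L. Girardin, Non-cooperative Fisher-KPP systems: asymptotic behavior of traveling waves, \emph{Math. Models Methods Appl. Sci.} 28 (2018).
\bibitem{GG} L. Girardin, Q. Griette, A Liouville-type result for non-cooperative Fisher-KPP systems and nonlocal equations in cylinders, \emph{Acta Appl. Math.} 170 (2020); arXiv:1912.06389.
\bibitem{GS} J.-S. Guo, M. Shimojo, Stability of traveling waves in non-cooperative systems with nonlocal dispersal of equal diffusivities, arXiv:2405.03909.
\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre, L. Ryzhik, A short proof of the logarithmic Bramson correction in Fisher-KPP equations, \emph{Netw. Heterog. Media} 8 (2013).
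\bibitem{MMP} P. Michel, S. Mischler, B. Perthame, General relative entropy inequality: an illustration on growth models, \emph{J. Math. Pures Appl.} 84 (2005).
\bibitem{Ph} B. L. Phillips, G. P. Brown, J. K. Webb, R. Shine, Invasion and the evolution of speed in toads, \emph{Nature} 439 (2006).
\bibitem{T} O. Turanova, On a model of a population with variable motility, \emph{Math. Models Methods Appl. Sci.} 25 (2015); arXiv:1409.4679.
\end{thebibliography}

\end{document}
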